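\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\ip}[1]{\langle #1\rangle}

\begin{document}
\title[Optimal Matrix Concentration]{Optimal Matrix Concentration: The Norm of an I.I.D.\ Sum Up to Constant Factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a sum of $N$ i.i.d.\ centered $d\times d$ random matrices. We determine the $q$-th moment of its operator norm up to absolute constants, for all $\log d\le q\le N$. It is the sum of two terms: the norm of the Gaussian matrix with the same covariance, and the largest norm of a sub-sum with at most $q$ summands. We also obtain a matrix Chernoff inequality that is sharp for every sum of independent positive semidefinite matrices.

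It follows that the error of an average of i.i.d.\ matrices decays at least like $N^{-1/2}$ from $N=\log d$ onward, with no logarithmic loss. In particular, the sample covariance matrix of a bounded isotropic vector attains the optimal rate $\sqrt{d/N}$ under $2+\eta$ moments. The subspace embedding bound conjectured by Nelson and Nguyen, and recently proved by Heidary, becomes a short corollary.
\end{abstract}
\maketitle

\section{Introduction.}

The analysis of a randomized algorithm in linear algebra often ends with a bound on the norm of a sum of independent random matrices. Subspace embeddings are the standard example. A random $m\times n$ matrix $\Pi$ embeds the range of an $n\times d$ matrix $U$ with orthonormal columns if $\norm{U^T\Pi^T\Pi U-I}\le\varepsilon$. When $\Pi$ has independent rows or blocks, the matrix inside the norm is such a sum. So is the error of a sample covariance matrix.

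The matrix Chernoff and Bernstein inequalities \cite{Rud,Tro15} determine these norms up to a factor logarithmic in $d$. The factor is needed for some sums and not for others, and the inequalities do not tell the cases apart. The history of the Nelson--Nguyen conjecture \cite{NN} shows what this costs. The conjecture asks for a subspace embedding with $O(d/\varepsilon^2)$ rows and $O(\log(d)/\varepsilon)$ non-zeros per column. Chernoff-type arguments give the right sparsity but lose a logarithm in the dimension \cite{Coh}. The universality theorem of Brailovskaya and van Handel \cite{BH} gives the right dimension but loses in the sparsity \cite{CDDR}. Chenakkod, Derezi\'nski and Dong \cite{CDD} reduced both losses to sub-polylogarithmic factors by iterating that theorem. Heidary \cite{Hei} then proved the conjecture through a computation specific to the model. This leaves open the general problem behind the conjecture.

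\begin{question}\label{q}
Which features of the summands determine the norm of a sum of independent random matrices up to absolute constants?
\end{question}

\subsection{Our Results.}

Let $X_1,\dots,X_N$ be independent centered symmetric $d\times d$ random matrices, and let $X=\sum_iX_i$. Rectangular matrices are covered by the usual symmetric dilation. Let $G$ be the Gaussian matrix whose entries have the same means and covariances as those of $X$. For a random matrix $A$ write $\norm{A}_{(q)}=(\E\norm{A}^q)^{1/q}$, so that $\norm A\le e\norm A_{(q)}$ with probability at least $1-e^{-q}$. We define the \emph{local norm} of the sum by
\[
X_I=\sum_{i\in I}X_i,\qquad \Lambda_q=\max_{|I|\le q}\norm{X_I},\qquad K_q=(\E\Lambda_q^q)^{1/q}.
\]
In this introduction $q$ is an integer with $q\ge\max\{4,\log d\}$, and the summands have finite $q$-th moments. Our main theorem answers Question \ref{q} for i.i.d.\ sums, at failure probabilities $1/d$ and below.

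\begin{theorem}[Two-sided formula]\label{t:main}
There are absolute constants $c,C>0$ such that, if the $X_i$ are identically distributed and $N\ge q$, then
\[
c\big(\norm{G}_{(q)}+K_q\big)\le\norm{X}_{(q)}\le C\big(\norm{G}_{(q)}+K_q\big).
\]
The upper bound holds for all independent centered summands and all $N$.
\end{theorem}

Thus a sum can be much larger than its Gaussian model for only one reason: about $\log d$ of its terms are already that large together. An i.i.d.\ sum is never much smaller than its Gaussian model. Table \ref{tab} compares this with earlier bounds. They all charge $q$ or $q^2$ times the size of one summand, whether or not the summands can align. Theorem \ref{t:upper} gives a form of the upper bound with constant $1$ on the Gaussian term.

\begin{table}[ht]\centering
\caption{Bounds on $\norm X_{(q)}$ for $q\asymp\log d$, up to constants. Here $\sigma^2=\norm{\E X^2}$ and $\norm{X_i}\le R$ almost surely, so that $K_q\le Rq$.}\label{tab}
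\begin{tabular}{l||c|c}
 & Upper bound & Sharp for every i.i.d.\ sum\\ \hline\hline
Matrix Bernstein \cite{Tro15} & $\sigma\sqrt q+Rq$ & no\\
Brailovskaya \& van Handel \cite{BH} & $\norm G_{(q)}+Rq^2$ & no\\
Tropp \cite{Tro26} & $\norm G_{(q)}+Rq$ & no\\ \hline
\textbf{Theorem \ref{t:main}} & $\norm G_{(q)}+K_q$ & yes, for $N\ge q$
\end{tabular}
\end{table}

The two halves of the theorem together give a statement that mentions neither $G$ nor $K_q$.

\begin{corollary}[Square root decay]\label{c:decay}
Let $X_1,X_2,\dots$ be i.i.d.\ and centered. For all $N\ge N_0\ge q$,
\[
\frac1{\sqrt N}\Big\|\sum_{i\le N}X_i\Big\|_{(q)}\le\frac{C}{\sqrt{N_0}}\Big\|\sum_{i\le N_0}X_i\Big\|_{(q)}.
\]
\end{corollary}

The type 2 inequality for the operator norm would give this with an extra factor $\sqrt q$. For positive semidefinite summands we prove a second formula, which needs neither a Gaussian term nor identical distributions.

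\begin{theorem}[Optimal matrix Chernoff inequality]\label{t:psd}
Let $Y_1,\dots,Y_N$ be independent positive semidefinite $d\times d$ matrices. Put $Y=\sum_iY_i$, $\mu=\norm{\E Y}$ and $K_q^+=(\E\max_{|I|\le q}\norm{Y_I}^q)^{1/q}$. Then
\[
\norm{Y-\E Y}_{(q)}\le C\Big(\sqrt{\mu K_q^+}+K_q^+\Big),\qquad
\tfrac12(\mu+K_q^+)\le\norm{Y}_{(q)}\le C(\mu+K_q^+).
\]
\end{theorem}

\paragraph{\textbf{Implications for Embeddings and Covariance Estimation.}}
Let $Y_1,Y_2,\dots$ be i.i.d.\ positive semidefinite with $\E Y_i=I$, and let $\operatorname{err}(N)=\norm{\frac1N\sum_{i\le N}Y_i-I}_{(q)}$. This is the distortion of a sketch with $N$ i.i.d.\ rows or blocks on a given subspace. It is also the error of a sample covariance matrix. We can identify the number of samples needed for constant accuracy, for every distribution.

\begin{corollary}\label{c:crit}
Let $N_*$ be the least $N\ge q$ for which $Y_1,\dots,Y_N$ satisfy $K_q^+\le2N$. Then $\operatorname{err}(N)>1$ for $q\le N<N_*$, and $\operatorname{err}(N)\le C\sqrt{N_*/N}$ for $N\ge N_*$.
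\end{corollary}

The local norm involves only $q$ summands at a time, so crude arguments can often estimate it. One such argument gives the following result.

\begin{corollary}[Optimal rate under $2+\eta$ moments]\label{c:cov}
Let $d\ge4$ and $p>2$. Let $x\in\R^d$ satisfy $\E xx^T=I$, $\norm x^2\le\alpha d$ almost surely, and $\E|\ip{x,u}|^p\le\beta$ for all unit vectors $u$. For $N\ge d$ independent copies of $x$, with probability at least $1-1/d$,
\[
\Big\|\frac1N\sum_{i\le N}x_ix_i^T-I\Big\|\le C(p,\alpha,\beta)\sqrt{d/N}.
\]
\end{corollary}

This is the rate for Gaussian vectors. The statement fails for $p=2$, as a random vector from $\{\sqrt d\,e_j\}$ shows. The best previous result known to us, due to Tikhomirov \cite{Tik18}, gives this rate for $p>4$. For $2<p\le4$ it gives $(d/N)^{1-2/p}\log^4(N/d)$.

Finally, Theorem \ref{t:main} yields the Nelson--Nguyen bound for $\varepsilon\ge d^{-O(1)}$ directly (Corollary \ref{c:nn}). That conclusion is due to Heidary \cite{Hei}. We include it to show that the general inequality is strong enough for this problem.

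\subsection{Further Related Work.}

For real random variables, two-sided moment formulas were found by Lata\l a \cite{Lat}. The noncommutative Rosenthal inequalities \cite{JZ} have constants that grow with $q$. For matrices with i.i.d.\ entries, the norm was determined by Seginer \cite{Seg}. A term governed by logarithmically many entries appears in the work of Lata\l a and \'Swi\k{a}tkowski \cite{LS} on Rademacher matrices. Norms of sub-sums are central to covariance estimation \cite{ALPT,Tik18}, but there the sub-sums have about $d$ terms.

Our formula leaves the Gaussian term as it is. That term is often evaluated sharply by \cite{BBH}. We do not obtain a two-sided formula for $q\ll\log d$.

\section{Main Results and Techniques.}

\subsection{Main Result.}

The upper bound allows a deterministic symmetric shift $A_0$. Here $\tr$ is the normalized trace, and $\sigma_*^2=\sup_{\norm u=\norm v=1}\operatorname{Var}\ip{u,Xv}$.

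\begin{theorem}[Upper bound]\label{t:upper}
Let $X=A_0+\sum_iX_i$ with independent centered symmetric $X_i$, and let $G$ be Gaussian with the same mean and covariance. For every integer $b\ge1$,
\[
(\E\tr X^{2b})^{1/2b}\le\E\norm G+2\sigma_*\sqrt b+6\,(\E\Lambda_b^{4b})^{1/4b}.
\]
Hence, with probability at least $1-\delta$, $\norm X$ is at most $(d/\delta)^{1/2b}$ times the right side.
\end{theorem}

\begin{theorem}[Lower bound]\label{t:lower}
If $A_0=0$, the $X_i$ are i.i.d., and $\max\{4,\log d\}\le q\le N$, then $\norm G_{(q)}\le C\norm X_{(q)}$.
\end{theorem}

The lower bound cannot hold for all independent sums, as one random sign plus $N-1$ zero summands shows.

\begin{proof}[Proof of Theorem \ref{t:main}]
The lower bound follows from Theorem \ref{t:lower} and Lemma \ref{l:standard}(a). For the upper bound take $b=\lfloor q/4\rfloor$, so that $2b\ge q/4$ and $d^{1/2b}\le e^4$. Theorem \ref{t:upper} and \eqref{e:gauss} give $\norm X_{(q/4)}\le C(\norm G_{(q)}+K_q)$. Lemma \ref{l:standard}(b) raises the order of the moment to $q$.
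\end{proof}

\subsection{Overview of the Techniques.}

We view $X$ as a multiplication operator on matrix-valued functions of the summands. Every such function $f$ is a sum of orthogonal components $f_I$, where $f_I$ depends on the summands indexed by $I$. The operator $X$ splits into three parts, which add an index to $I$, remove an index, or preserve $I$. This splitting is classical in quantum probability \cite{HP}, and Heidary \cite{Hei} introduced it to the study of sparse embeddings.

The first two parts depend only on covariances, so they are controlled by $G$. The third part multiplies $f_I$ by the sub-sum $X_I$. Its norm on functions of degree $q$ can be of order $Rq$, because a function may concentrate on very unlikely values of the summands.

Our main step is to show that the functions we need cannot concentrate in this way. We only apply the third part to powers of $X$. Fixing a few summands changes a power of $X$ by an amount controlled by their own sub-sums. From this we deduce that the density $\sum_I|f_I|^2$ has second moment $e^{O(q)}$. A factor $e^{O(q)}$ is harmless in a $q$-th moment, so the worst case $Rq$ may be replaced by $K_q$. The idea of bounding a fourth moment by conditional influences comes from global hypercontractivity \cite{KLLM}.

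For the lower bound we move a power of $G$ to the probability space of the summands, and use it as a test function for $X$. Cauchy's integral formula shows that this function cannot concentrate either.

\subsection{Outline of the Paper.}

Section \ref{s:prelim} collects standard facts and sets up the splitting. Section \ref{s:local} proves the main estimate. Sections \ref{s:upper} and \ref{s:lower} prove the upper and lower bounds, and Section \ref{s:final} proves the corollaries.

\section{Preliminaries.}\label{s:prelim}

\subsection{Notation.}

We write $a\lesssim b$ when $a\le Cb$ for an absolute constant $C$. The norm $\norm\cdot$ without a subscript is the operator or Euclidean norm, and $\norm Z_{L_r}$ is the $L_r$ norm of a scalar random variable. For a real or complex matrix $A$ put $|A|^2=\tr A^*A$. For a random matrix put $\norm A_r=(\E\tr(A^*A)^{r/2})^{1/r}$. This norm is nondecreasing in $r$, and
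\[
\norm A_r\le\norm A_{(r)}\le d^{1/r}\norm A_r,\qquad\norm{A^b}_2\le\norm A_{2b}^b .
\]
The norm $\norm\cdot_2$ comes from the inner product $\ip{f,g}=\E\tr f^*g$.

In Sections \ref{s:prelim}--\ref{s:lower} we assume that each summand takes finitely many values. The general case follows by taking conditional expectations along increasing finite $\sigma$-fields. This preserves independence, means, positivity and equality of distributions, and the quantities in the theorems converge.

\subsection{Measure Concentration.}

Write $G=A_0+\sum_kg_kA_k$ with independent standard Gaussians $g_k$. The function $\norm G$ is $\sigma_*$-Lipschitz in $(g_k)$. Gaussian concentration \cite{BLM} and comparison with a single $\ip{u,Gv}$ give
\begin{equation}\label{e:gauss}
\norm G_{(r)}\asymp\E\norm G+\sigma_*\sqrt r\qquad(r\ge1).
\end{equation}
Put $\gamma_b=\E\norm G+2\sigma_*\sqrt b$.

\begin{lemma}\label{l:gauss}
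If $F,F'$ are matrix-valued polynomials in $(g_k)$ of degree at most $b$, then $|\ip{F',GF}|\le\gamma_b\norm F_2\norm{F'}_2$.
\end{lemma}
\begin{proof}
The form is symmetric, so we may take $F'=F$ and $\norm F_2=1$. The logarithmic Sobolev inequality gives $\operatorname{Ent}(|F|^2)\le2\E|\nabla F|^2\le2b$. Also $\log\E e^{\lambda(\norm G-\E\norm G)}\le\lambda^2\sigma_*^2/2$. By the variational formula for entropy, for every $\lambda>0$,
\[
|\ip{F,GF}|\le\E\big[\norm G\,|F|^2\big]\le\E\norm G+\lambda\sigma_*^2/2+2b/\lambda .
\]
Optimize over $\lambda$.
\end{proof}

\begin{lemma}\label{l:standard}
Let $A_0=0$ and $q\ge4$. Then \textup{(a)} $K_q\le4\norm X_{(q)}$, and \textup{(b)} $\norm X_{(q)}\lesssim\norm X_{(q/4)}+K_q$.
\end{lemma}
\begin{proof}
Let $S=\sum_i\epsilon_iX_i$ with independent random signs. By symmetrization, $\norm S_{(r)}$ and $\norm X_{(r)}$ agree within a factor $2$ for $r\ge1$.

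(a) Fix the $X_i$, and let $I$ attain $\Lambda_q$. The signs in $I$ are all $+1$ with probability at least $2^{-q}$. Jensen's inequality in the other signs gives $\E_\epsilon\norm S^q\ge2^{-q}\Lambda_q^q$.

(b) The Hoffmann-J\o rgensen inequality \cite[Proposition 6.7]{LT} gives
\[
\Pb(\norm S>3t)\le4\Pb(\norm S>t)^2+\Pb(\Lambda_1>t).
\]
Integrate against $2rt^{2r-1}dt$ and use $t^r\Pb(\norm S>t)\le\E\norm S^r$. This yields $\norm S_{(2r)}\lesssim\norm S_{(r)}+\norm{\Lambda_1}_{L_{2r}}$. Apply it with $r=q/4$ and $r=q/2$.
\end{proof}

\subsection{The Hoeffding Decomposition.}

Let $E_i$ be expectation over $X_i$ alone, and let $D_i=\mathrm{Id}-E_i$. For $W\subset[N]$, let $E_W$ and $D_W$ be the products of these operators over $i\in W$, and let $\cF_W=\sigma(X_i:i\in W)$. A matrix-valued function $f$ of the summands has the orthogonal decomposition
\[
f=\sum_If_I,\qquad f_I=D_IE_{[N]\setminus I}f .
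\]
It has \emph{degree at most} $b$ if $f_I=0$ for $|I|>b$. We put
\[
L_f=\sum_I|f_I|^2,\qquad\text{so that}\qquad\E L_f=\norm f_2^2 .
\]
The next inequality goes back to Bourgain \cite{Bou}; see also \cite[Chapter 10]{OD}.

\begin{lemma}\label{l:square}
If $f$ has degree at most $b$, then $\E|f|^4\le144^b\,\E L_f^2$.
\end{lemma}
\begin{proof}
Symmetrization in coordinate $i$ gives $\E|u|^4\le\E|E_iu+2\epsilon_iD_iu|^4$ for any $u$. Applying this in every coordinate gives $\E|f|^4\le\E|\sum_I2^{|I|}f_I\prod_{i\in I}\epsilon_i|^4$. By Bonami's inequality in the signs, this is at most $9^b\,\E(\sum_I4^{|I|}|f_I|^2)^2$.
\end{proof}

Regard $X_i$ as the operator of left multiplication. Since $E_iX_iE_i=0$, we have
\begin{equation}\label{e:split}
X=A_0+B+B^*+T,\qquad B=\sum_iD_iX_iE_i,\qquad T=\sum_iD_iX_iD_i .
\end{equation}
The operator $T$ is self-adjoint.

\begin{lemma}\label{l:split}
If $f,g$ have degree at most $b$, then
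\[
|\ip{f,(A_0+B+B^*)g}|\le\gamma_b\norm f_2\norm g_2,\qquad\norm{Tf}_2^2\le\E[L_f\Lambda_b^2].
\]
\end{lemma}
\begin{proof}
Let $(\phi_{ik})_k$ be an orthonormal basis of the mean zero functions of $X_i$, and write $X_i=\sum_k\phi_{ik}A_{ik}$. We may take $G=A_0+\sum_{i,k}g_{ik}A_{ik}$. The map
\[
\iota:\prod_{i\in I}\phi_{ik_i}\longmapsto\prod_{i\in I}g_{ik_i}
\]
extends to an isometry that preserves degree. Consider two such monomials. Their pairing through $g_{ik}$ is $1$ if one is obtained from the other by adding the factor indexed by $(i,k)$, and is $0$ otherwise. The same holds for the operator $D_i\phi_{ik}E_i+E_i\phi_{ik}D_i$. Hence $\ip{f,(A_0+B+B^*)g}=\ip{\iota f,G\iota g}$, and Lemma \ref{l:gauss} gives the first bound.

Next, $Tf_I=\sum_{i\in I}D_i(X_if_I)$ is the $I$-component of $X_If_I$. Therefore $\norm{Tf}_2^2\le\sum_I\E[\norm{X_I}^2|f_I|^2]$, which gives the second bound.
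\end{proof}

\section{The Local Estimate.}\label{s:local}

For $W\subset[N]$ define
\[
k_W=\max_{V\subset W}\norm{X_V},\qquad
h_W(f)=\sum_{I\supset W}\E\big[|f_I|^2\,\big|\,\cF_W\big]=\E\big[|D_Wf|^2\,\big|\,\cF_W\big].
\]
The two expressions for $h_W$ agree because distinct components $f_I$ with $I\supset W$ are orthogonal conditionally on $\cF_W$. We call $f$ \emph{$(b,\theta)$-global} if it has degree at most $b$, $\norm f_2\le1$, and
\[
h_W(f)\le4^{|W|}(1+k_W/\theta)^{2b}\qquad\text{whenever }|W|\le b .
\]

\begin{lemma}[Local estimate]\label{l:local}
Let $f$ be $(b,\theta)$-global with $\theta\ge\norm{\Lambda_b}_{L_{4b}}$. Then $\norm{L_f}_{L_2}\le32^b$. Moreover, for every random variable $Z$,
\[
\E[L_fZ^2]\le32\,\norm Z_{L_{4b}}^2 .
\]
In particular, $\norm{Tf}_2\le6\norm{\Lambda_b}_{L_{4b}}$.
\end{lemma}
\begin{proof}
Let $\psi(t)=(1+t/\theta)^{2b}$. If $I\cap J=W$, then $|f_I|^2$ and $|f_J|^2$ are independent conditionally on $\cF_W$. Group the pairs $(I,J)$ by their intersection to get
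\[
\E L_f^2\le\sum_{|W|\le b}\E\,h_W(f)^2\le4^b\sum_{|W|\le b}\E\big[h_W(f)\psi(k_W)\big]
=4^b\sum_{|I|\le b}\sum_{W\subset I}\E\big[|f_I|^2\psi(k_W)\big].
\]
Each $I$ has at most $2^b$ subsets, and $k_W\le\Lambda_b$. Hence
\[
\E L_f^2\le8^b\,\E[L_f\psi(\Lambda_b)]\le8^b\,\norm{L_f}_{L_2}\,\norm{1+\Lambda_b/\theta}_{L_{4b}}^{2b}\le32^b\norm{L_f}_{L_2}.
\]
This proves the first claim. Since $\E L_f\le1$, H\"older's inequality gives
\[
\E[L_fZ^2]\le\big(\E[L_fZ^{2b}]\big)^{1/b}\le\big(\norm{L_f}_{L_2}\norm Z_{L_{4b}}^{2b}\big)^{1/b}\le32\norm Z_{L_{4b}}^2 .
\]
The last claim follows from Lemma \ref{l:split}.
\end{proof}

\begin{lemma}[Powers are global]\label{l:power}
If $M=\norm X_{2b}>0$ and $0\le j\le b$, then $f=(X/M)^j$ is $(b,M)$-global.
\end{lemma}
\begin{proof}
Clearly $f$ has degree at most $j$, and $\norm f_2\le1$. Expand $D_W=\sum_{V\subset W}(-1)^{|W\setminus V|}E_{W\setminus V}$. The matrix $X-X_V$ is independent of $\cF_V$, and $\norm{X-X_V}_{2b}\le M$ by Jensen's inequality. Therefore
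\[
\E\big[|E_{W\setminus V}f|^2\,\big|\,\cF_W\big]\le\E\big[|f|^2\,\big|\,\cF_V\big]\le M^{-2j}\big(\norm{X_V}+M\big)^{2j}\le(1+k_W/M)^{2b}.
\]
Apply the triangle inequality in conditional $L_2$ to the $2^{|W|}$ terms.
\end{proof}

\section{Upper Bounds.}\label{s:upper}

In both proofs we put $M=\norm X_{2b}$, $f=(X/M)^b$ and $g=(X/M)^{b-1}$. Then $\norm f_2=1$, $\norm g_2\le1$ and $Xg=Mf$. By \eqref{e:split},
\begin{equation}\label{e:M}
M=\ip{f,Xg}=\ip{f,(A_0+B+B^*)g}+\ip{Tf,g}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{t:upper}]
We may assume $M>\norm{\Lambda_b}_{L_{4b}}$. By Lemma \ref{l:split}, the first term in \eqref{e:M} is at most $\gamma_b$. By Lemmas \ref{l:local} and \ref{l:power}, the second is at most $6\norm{\Lambda_b}_{L_{4b}}$. The probability bound follows from $\E\norm X^{2b}\le dM^{2b}$ and Markov's inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:psd}]
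Let $X_i=Y_i-\E Y_i$, $A_0=0$, $b=\lfloor q/4\rfloor$ and $\Lambda^+=\max_{|I|\le q}\norm{Y_I}$. Since $\Lambda_q\le\Lambda^++\E\Lambda^+$, we have $K_q\le2K_q^+$. We claim that
\begin{equation}\label{e:claim}
M\le2\sqrt{6\mu K_q^+}+12K_q^+ .
\end{equation}
We may assume $M>2K_q^+$, so Lemma \ref{l:local} applies to both $f$ and $g$.

Let $(u,v)$ be $(f,g)$ or $(g,f)$. Since $D_iu$ is orthogonal to $(\E Y_i)E_iv$, the Cauchy--Schwarz inequality gives
\[
\ip{u,Bv}=\sum_i\ip{D_iu,Y_iE_iv}\le\Big(\sum_i\ip{D_iu,Y_iD_iu}\Big)^{1/2}\Big(\sum_i\ip{E_iv,Y_iE_iv}\Big)^{1/2}.
\]
Multiplication by $Y_i$ involves only coordinate $i$, so the cross terms between distinct components vanish in both sums. By Lemma \ref{l:local},
\[
\sum_i\ip{D_iu,Y_iD_iu}=\sum_I\ip{u_I,Y_Iu_I}\le\E[L_u\Lambda^+]\le\big(\E[L_u(\Lambda^+)^2]\big)^{1/2}\le6K_q^+ .
\]
Also
\[
\sum_i\ip{E_iv,Y_iE_iv}=\sum_I\sum_{i\notin I}\ip{v_I,(\E Y_i)v_I}\le\mu .
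\]
Together with $\norm{Tf}_2\le12K_q^+$ and \eqref{e:M}, this proves \eqref{e:claim}.

Now $\norm X_{(q/4)}\le e^4M$, and Lemma \ref{l:standard}(b) gives the deviation bound. The upper bound on $\norm Y_{(q)}$ follows from it. The lower bound holds because $\norm Y\ge\Lambda^+$ and $\E\norm Y\ge\mu$.
\end{proof}

\section{Lower Bound: Proof of Theorem \ref{t:lower}.}\label{s:lower}

Let $b=\lfloor q/4\rfloor$ and $M=\norm G_{2b}$. By \eqref{e:gauss} and $d^{1/2b}\le e^4$, we have $\norm G_{(q)}\lesssim M$ and $\gamma_{b+1}\le C_1M$ for an absolute constant $C_1\ge1$. It suffices to prove $M\lesssim\norm X_{(q)}$.

We make two reductions. Replacing $X$ by a sum of $a$ independent copies multiplies $G$ by $\sqrt a$, and multiplies $\norm X_{(q)}$ by at most $a$. So we may assume $N\ge4C_1b$. We may also assume $M>4K_q$, since otherwise Lemma \ref{l:standard}(a) finishes the proof.

\medskip\noindent\textbf{Step 1: moving Gaussian polynomials to the sample space.}
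Let $(\phi_k)$ be an orthonormal basis of the mean zero functions of $X_1$. Write
\[
X_i=N^{-1/2}\sum_k\phi_k(X_i)A_k,\qquad G=\sum_kg_kA_k .
\]
We use the Wiener chaos expansion \cite{Jan}. For a symmetric matrix-valued tensor $u$ of order $r$, let $H_r(u)=\sum u_{k_1\dots k_r}\,{:}g_{k_1}\cdots g_{k_r}{:}$ be the associated Wick polynomial. We identify $u$ with the symmetric kernel
\[
u(z_1,\dots,z_r)=\sum u_{k_1\dots k_r}\prod_{j}\phi_{k_j}(z_j),
\]
which has mean zero in each argument. Then $\norm{H_r(u)}_2^2=r!\,\norm u_2^2$. For $r\le b+1$, the formula
\[
JH_r(u)=\sqrt{r!\Big/\binom Nr}\ \sum_{|I|=r}u\big((X_i)_{i\in I}\big)
\]
therefore defines an isometry $J$ that preserves degree.

Multiplication by $G$ equals $P+P^*$, where $P$ raises the order by one. Explicitly, $PH_r(u)=H_{r+1}(\tilde u)$ with
\[
\tilde u(z_0,\dots,z_r)=\frac1{r+1}\sum_{j=0}^r\Big(\sum_k\phi_k(z_j)A_k\Big)u\big((z_l)_{l\ne j}\big).
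\]
On the sample space, for $r\le b$,
\[
BJH_r(u)=\sqrt{r!\Big/\binom Nr}\ \frac{r+1}{\sqrt N}\sum_{|I|=r+1}\tilde u\big((X_i)_{i\in I}\big)=\sqrt{1-r/N}\ JPH_r(u).
\]
By Lemma \ref{l:gauss}, $P$ has norm at most $\gamma_{b+1}$ on each chaos of order $r\le b$. It maps different orders to orthogonal spaces, and $1-\sqrt{1-r/N}\le b/N$. So for $F,F'$ of norm one and degrees at most $b$ and $b+1$,
\begin{equation}\label{e:transfer}
\big|\ip{JF',(B+B^*)JF}-\ip{F',GF}\big|\le\frac{2b}{N}\gamma_{b+1}\le\frac M2 .
\end{equation}

We take $F=(G/M)^b$, $F'=GF/\norm{GF}_2$ and $f=JF$. Then $\ip{F',GF}=\norm G_{2b+2}^{b+1}/M^b\ge M$. By \eqref{e:split} and \eqref{e:transfer},
\begin{equation}\label{e:test}
\norm{Xf}_2\ge\ip{JF',Xf}\ge M/2-\norm{Tf}_2 .
\end{equation}

\medskip\noindent\textbf{Step 2: the function $f$ is $(b,M/4)$-global.}
Write $F=\sum_{r\le b}H_r(u_r)$. Fix $W$ with $|W|=w\le b$, and fix values $z_i$ of $X_i$ for $i\in W$. Let $u_r(z_W,\cdot)$ be the kernel with $w$ arguments frozen at these values, and let $(r)_w=r(r-1)\cdots(r-w+1)$. Counting the sets $I\supset W$ of size $r$ gives
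\[
h_W(f)=\sum_{r\ge w}r!\,\frac{(r)_w}{(N)_w}\,\norm{u_r(z_W,\cdot)}_2^2 .
\]
Let $\partial_i$ be the derivative with respect to $(g_k)$ in the direction $N^{-1/2}(\phi_k(z_i))_k$. Then $\partial_iH_r(u)=N^{-1/2}rH_{r-1}(u(z_i,\cdot))$, so
\[
\Big\|\prod_{i\in W}\partial_i\,F\Big\|_2^2=N^{-w}\sum_{r\ge w}r!\,(r)_w\,\norm{u_r(z_W,\cdot)}_2^2 .
\]
Since $(N)_w\ge(N/2)^w$, we obtain $h_W(f)\le2^w\norm{\prod_{i\in W}\partial_i\,F}_2^2$.

A step of length $t_i$ in the $i$-th direction adds $t_iz_i$ to $G$. Hence $\prod_{i\in W}\partial_i\,F$ is the coefficient of $\prod_{i\in W}t_i$ in
\[
M^{-b}\Big(G+\sum_{i\in W}t_iz_i\Big)^b .
\]
By Cauchy's formula, the norm of this coefficient is at most the maximum norm of the polynomial over complex $t_i$ with $|t_i|=1$. By convexity, $\norm{\sum_it_iz_i}\le k_W$ for $t\in[0,1]^W$. Splitting real and imaginary parts by sign gives $\norm{\sum_it_iz_i}\le4k_W$ on the torus. Using $\norm{A^b}_2\le\norm A_{2b}^b$, we conclude that
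\[
h_W(f)\le2^w(1+4k_W/M)^{2b}.
\]

\medskip\noindent\textbf{Step 3: conclusion.}
Since $M/4>K_q\ge\norm{\Lambda_b}_{L_{4b}}$, Lemma \ref{l:local} gives $\norm{Tf}_2\le6K_q$ and $\norm{L_f}_{L_2}\le32^b$. By Lemma \ref{l:square}, $(\E|f|^4)^{1/2b}\le12\cdot32$. As $\E|f|^2=1$, H\"older's inequality gives
\[
\norm{Xf}_2^2\le\big(\E[\norm X^{2b}|f|^2]\big)^{1/b}\le\norm X_{(4b)}^2\,(\E|f|^4)^{1/2b}\le400\norm X_{(q)}^2 .
\]
By \eqref{e:test} and Lemma \ref{l:standard}(a), $M/2\le20\norm X_{(q)}+6K_q\le44\norm X_{(q)}$. \qed

\section{Final Results for Covariance Estimation and OSE.}\label{s:final}

\subsection{Square Root Decay.}

\begin{proof}[Proof of Corollary \ref{c:decay}]
Let $K_q(N)$ be the local norm of the first $N$ summands. Given these summands, split a set attaining $\Lambda_q$ into four nearly equal parts. One part $I$ has $|I|\le q/2$ and $\norm{X_I}\ge\Lambda_q/4$.

Choose an independent uniformly random subset of $[N]$ of size $N_0$. It contains $I$ with probability at least $(N_0/2N)^{q/2}$. The summands in this subset have the same law as $X_1,\dots,X_{N_0}$. Hence
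\[
K_q(N)\le4\sqrt{2N/N_0}\ K_q(N_0).
\]
The Gaussian term scales exactly by $\sqrt{N/N_0}$. Apply the upper bound of Theorem \ref{t:main} at $N$ and the lower bound at $N_0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:crit}]
The number $N_*$ is finite because $K_q^+\le qN^{1/q}\norm{Y_1}_{(q)}$. If $q\le N<N_*$, then $\norm{\sum_{i\le N}Y_i}_{(q)}\ge K_q^+>2N$, so $\operatorname{err}(N)>1$. Theorem \ref{t:psd} gives $\operatorname{err}(N_*)\lesssim1$, and Corollary \ref{c:decay} handles larger $N$.
\end{proof}

\subsection{Covariance Estimation.}

\begin{proof}[Proof of Corollary \ref{c:cov}]
Let $q=\max\{4,\lceil\log d\rceil\}\le d$ and $Y_i=x_ix_i^T$. We show that the first $d$ samples satisfy $K_q^+\le C(p,\alpha,\beta)d$. Theorem \ref{t:psd} then bounds $\operatorname{err}(d)$ by a constant. Corollary \ref{c:decay} and Markov's inequality finish the proof.

Since $K_q^+\le q\alpha d$, we may assume that $d$ is large in terms of $p,\alpha,\beta$. We use a coloring argument from \cite{Tik18}. Join $i\ne j$ in $[d]$ if $|\ip{x_i,x_j}|>d/q$. Conditionally on $x_i$, this has probability at most
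\[
\rho=\beta(\alpha q^2/d)^{p/2}.
\]
For large $d$ we have $d\rho\le d^{-c}$, where $c=(p-2)/4$.

Let $\chi$ be the largest number of vertices on a path with increasing indices. Then $\Pb(\chi\ge k)\le d(d\rho)^{k-1}\le d^{1-c(k-1)}$. Hence $\norm\chi_{L_q}\lesssim1+1/c$.

Color each vertex by the number of vertices on the longest increasing path that ends at it. This is a proper coloring with $\chi$ colors. Take at most $q$ vectors of one color. Their Gram matrix has diagonal entries at most $\alpha d$, and the other entries are at most $d/q$ in absolute value. Its norm is therefore at most $(\alpha+1)d$. Thus $\max_{|I|\le q}\norm{Y_I}\le\chi(\alpha+1)d$, as required.
\end{proof}

\subsection{Oblivious Subspace Embeddings.}

Let $s$ divide $m$, and put $p=s/m$. The OSNAP matrix is $\Pi=S/\sqrt s$, where $S$ is $m\times n$ and each column of $S$ consists of $s$ subcolumns of length $1/p$. The subcolumns are independent, uniformly random signed coordinate vectors.

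\begin{corollary}[cf.\ \cite{Hei}]\label{c:nn}
Let $U$ be $n\times d$ with $U^TU=I$ and $d\le m$. For every integer $q$ with $\max\{4,\log(2m)\}\le q\le m$,
\[
\norm{U^T\Pi^T\Pi U-I}_{(q)}\lesssim\sqrt{(d+q)/m}+q/s .
\]
Hence for $\varepsilon\ge d^{-O(1)}$, distortion $\varepsilon$ and failure probability $\delta$ are attained with $m=O((d+\log(1/\delta))/\varepsilon^2)$ and $s=O(\log(d/\delta)/\varepsilon)$.
\end{corollary}
\begin{proof}
\textbf{Step 1: reduction to an i.i.d.\ sum.}
The matrix $S^TS-sI$ has zero diagonal. Decoupling \cite[Section 6.1]{Ver} bounds the left side by $(4/s)\norm{(SU)^TS'U}_{(q)}$, where $S'$ is an independent copy of $S$.

Let $\Xi$ have i.i.d.\ entries that equal $\pm1$ with probability $p/2$ each and vanish otherwise. We use the coupling of \cite[Section 2]{Hei}. In each subcolumn of $\Xi$ keep one non-zero entry chosen uniformly, or draw a fresh signed coordinate vector if there is none. The result has the law of $S$, and $\E[\Xi\mid S]=cS$ with $c\ge1-1/e$. By Jensen's inequality, it suffices to bound
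\[
X=\sum_{i\le m}a_i{a_i'}^T,
\]
where $a_i^T$ and ${a_i'}^T$ are the rows of two independent copies of $\Xi U$.

The entries of $X$ are uncorrelated with variance $p^2m$. So $\norm G_{(q)}\lesssim p\sqrt{m(d+q)}=s\sqrt{(d+q)/m}$. By the Cauchy--Schwarz inequality, $K_q\le\norm\Lambda_{L_q}$, where
\[
\Lambda=\sup\Big\{\Big\|\sum_iy_ia_i\Big\|^2:\ \norm y=1,\ y\text{ is $q$-sparse}\Big\}.
\]

\medskip\noindent\textbf{Step 2: the local norm.}
We use a splitting argument as in \cite{ALPT}. Let $\varrho=\max_i\norm{a_i}$, and let $Q$ be a uniformly random subset of $[m]$. For a unit vector $y$,
\[
\Big\|\sum_iy_ia_i\Big\|^2\le\varrho^2+4\,\E_Q\Big\langle\sum_{i\in Q}y_ia_i,\sum_{j\notin Q}y_ja_j\Big\rangle .
\]
Let $\mathcal N$ be a union of $1/4$-nets of the unit spheres of all $q$-element supports, with $|\mathcal N|\le(9em/q)^q$. Let $v_y$ be the vector $\sum_{i\in Q}y_ia_i$ scaled to unit length, or zero if that vector vanishes. Put
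\[
Z_Q=\max_{y,y'\in\mathcal N}\Big|\sum_{j\notin Q}y_j'\ip{a_j,v_y}\Big| .
\]
The net argument for bilinear forms gives $\Lambda\le\varrho^2+8\sqrt\Lambda\,\E_QZ_Q$. Hence $\Lambda\lesssim\varrho^2+(\E_QZ_Q)^2$.

Condition on $Q$ and its rows. Each sum in $Z_Q$ is then a linear combination of independent entries of $\Xi$, with coefficients of Euclidean norm at most one. These entries are subgaussian with variance proxy $O(1/\log(e/p))$, because $\log(1+p(\cosh t-1))\lesssim t^2/\log(e/p)$. Therefore
\[
\norm{Z_Q}_{L_{2q}}^2\lesssim q\,\frac{\log(em/q)}{\log(e/p)}\lesssim q+q\log_+(sp/q)\lesssim q+\sqrt{spq}.
\]
Each $\norm{a_i}$ is a convex $1$-Lipschitz function of independent bounded variables, with mean at most $\sqrt{pd}$. Convex concentration \cite[Theorem 6.10]{BLM} and $q\ge\log m$ give $\norm\varrho_{L_{2q}}^2\lesssim pd+q$. Thus
\[
K_q\lesssim pd+q+\sqrt{spq}.
\]
Apply Theorem \ref{t:main} to the symmetric dilation of $X$ and divide by $s$. For the last claim take $q\asymp\log(d/\delta)$ and use Markov's inequality.
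\end{proof}

\begin{thebibliography}{99}
\bibitem{ALPT} R. Adamczak, A. Litvak, A. Pajor, N. Tomczak-Jaegermann. Quantitative estimates of the convergence of the empirical covariance matrix in log-concave ensembles. \emph{J. Amer. Math. Soc.} 23 (2010).
\bibitem{BBH} A. Bandeira, M. Boedihardjo, R. van Handel. Matrix concentration inequalities and free probability. \emph{Invent. Math.} 234 (2023).
\bibitem{BLM} S. Boucheron, G. Lugosi, P. Massart. \emph{Concentration Inequalities}. Oxford University Press, 2013.
\bibitem{Bou} J. Bourgain. Walsh subspaces of $L^p$-product spaces. \emph{S\'eminaire d'Analyse Fonctionnelle}, \'Ecole Polytechnique, 1979--1980.
\bibitem{BH} T. Brailovskaya, R. van Handel. Universality and sharp matrix concentration inequalities. \emph{Geom. Funct. Anal.} 34 (2024).
\bibitem{CDD} S. Chenakkod, M. Derezi\'nski, X. Dong. Optimal subspace embeddings: resolving Nelson-Nguyen conjecture up to sub-polylogarithmic factors. \emph{SODA} 2026.
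\bibitem{CDDR} S. Chenakkod, M. Derezi\'nski, X. Dong, M. Rudelson. Optimal embedding dimension for sparse subspace embeddings. \emph{STOC} 2024.
\bibitem{Coh} M. Cohen. Nearly tight oblivious subspace embeddings by trace inequalities. \emph{SODA} 2016.
\bibitem{Hei} D. Heidary. SparseStack is an optimal oblivious subspace embedding. arXiv:2609.02978, 2026.
\bibitem{HP} R. Hudson, K. Parthasarathy. Quantum Ito's formula and stochastic evolutions. \emph{Comm. Math. Phys.} 93 (1984).
\bibitem{Jan} S. Janson. \emph{Gaussian Hilbert Spaces}. Cambridge University Press, 1997.
\bibitem{JZ} M. Junge, Q. Zeng. Noncommutative Bennett and Rosenthal inequalities. \emph{Ann. Probab.} 41 (2013).
\bibitem{KLLM} P. Keevash, N. Lifshitz, E. Long, D. Minzer. Hypercontractivity for global functions and sharp thresholds. \emph{J. Amer. Math. Soc.} 37 (2024).
\bibitem{Lat} R. Lata\l a. Estimation of moments of sums of independent real random variables. \emph{Ann. Probab.} 25 (1997).
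\bibitem{LS} R. Lata\l a, W. \'Swi\k{a}tkowski. Norms of randomized circulant matrices. \emph{Electron. J. Probab.} 27 (2022).
\bibitem{LT} M. Ledoux, M. Talagrand. \emph{Probability in Banach Spaces}. Springer, 1991.
\bibitem{NN} J. Nelson, H. Nguyen. OSNAP: faster numerical linear algebra algorithms via sparser subspace embeddings. \emph{FOCS} 2013.
\bibitem{OD} R. O'Donnell. \emph{Analysis of Boolean Functions}. Cambridge University Press, 2014.
\bibitem{Rud} M. Rudelson. Random vectors in the isotropic position. \emph{J. Funct. Anal.} 164 (1999).
\bibitem{Seg} Y. Seginer. The expected norm of random matrices. \emph{Combin. Probab. Comput.} 9 (2000).
\bibitem{Tik18} K. Tikhomirov. Sample covariance matrices of heavy-tailed distributions. \emph{Int. Math. Res. Not.} (2018).
\bibitem{Tro15} J. Tropp. An introduction to matrix concentration inequalities. \emph{Found. Trends Mach. Learn.} 8 (2015).
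\bibitem{Tro26} J. Tropp. Comparison theorems for the extreme eigenvalues of a random symmetric matrix. arXiv:2603.04365, 2026.
\bibitem{Ver} R. Vershynin. \emph{High-Dimensional Probability}. Cambridge University Press, 2018.
\end{thebibliography}
\end{document}
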